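\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\pv}{\mathrm{p.v.}}

\begin{document}
\title{Carleson's Theorem and Degenerate Simplexes\\ in Arbitrary UMD Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a complex Banach space, and let $S_tf$ be the part of
$f\in\mathcal S(\R;X)$ with frequencies below $t$. We prove that
\[
\Big\|\sup_{t\in\R}\|S_tf\|_X\Big\|_{L^p(\R)}\lesssim\|f\|_{L^p(\R;X)},
\qquad 1<p<\infty,
\]
for every UMD space $X$. Hence the Fourier series of an $X$-valued $L^p$
function converges almost everywhere, which answers a question of Rubio de
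Francia. The same bound holds for the polynomial Carleson operator of any
degree, and for the $\rho$-variation of $S_tf$ when $\rho$ is large. As a
consequence, maximal simplex multipliers, degenerate or not, satisfy mixed
estimates for inputs with values in arbitrary UMD spaces.
\end{abstract}

\section{Introduction}

Expanding an AKNS system in powers of its potential leads to the maximal
simplex operators
\[
C_n^{\vec\epsilon}:(f_1,\dots,f_n)\mapsto\sup_t\bigg|\int_{\xi_1<\dots<\xi_n<t}
\Big[\prod_{j=1}^n\hat f_j(\xi_j)\Big]e^{2\pi ix\vec\epsilon\cdot\vec\xi}\,d\vec\xi\,\bigg|;
\]
see \cite{CK,MTT2}. The vector $\vec\epsilon$ is called degenerate when two
consecutive entries cancel. In that case $L^p$ estimates can fail \cite{MTT1}.
Kesler \cite{K1,K2} recovered \emph{mixed} estimates for several degenerate
operators by measuring some inputs in the norm $\|f\|_{W_p}=\|\hat f\|_{L^{p'}}$.

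Two linear facts lie under this theory. One is the Christ--Kiselev
decomposition \cite{CK}, which treats the inputs in $W_p$. The other is the
Carleson--Hunt theorem \cite{C,H}, which is the case $n=1$. Suppose now that
the inputs take values in a Banach space, as they do for systems with
infinitely many components. The first fact then needs only a Hausdorff--Young
inequality. Whether the second survives is an old problem, and the purpose of
this article is to solve it.

\begin{definition}
A Banach space $X$ is UMD if for each $1<s<\infty$ there is $\beta_s$ with
$\|\sum_k\pm d_k\|_{L^s(X)}\le\beta_s\|\sum_kd_k\|_{L^s(X)}$ for all finite
martingale difference sequences $(d_k)$ and all choices of signs.
\end{definition}

\begin{definition}
For an $X$-valued path $u$ let
$V^\rho(u)=\sup_{t_0<\dots<t_N}\big(\sum_k\|u(t_k)-u(t_{k-1})\|^\rho\big)^{1/\rho}$.
For $f\in\mathcal S(\R;X)$ and $\nu\ge1$ set
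\begin{gather*}
S_tf(x)=\int_{-\infty}^t\hat f(\xi)e^{2\pi ix\xi}\,d\xi,\qquad
\mathcal V^\rho f(x)=V^\rho\big(t\mapsto S_tf(x)\big),\\
\mathcal C_\nu f(x)=\sup_Q\Big\|\pv\int_\R f(x-y)e^{2\pi iQ(y)}\,\frac{dy}y\Big\|,
\end{gather*}
where $Q$ ranges over the real polynomials of degree at most $\nu$.
\end{definition}

If $S_0$ is bounded on $L^p(\R;X)$, then $X$ is UMD by a theorem of Bourgain
\cite{B1}. Rubio de Francia \cite{RdF} proved Carleson's theorem in UMD
function lattices and asked whether it holds in every UMD space. For general
UMD spaces, Parcet, Soria and Xu \cite{PSX} showed that the $N$th partial sum
of the Fourier series is $o(\log\log N)$ almost everywhere. The strongest
positive answer known to us is due to Hyt\"onen and Lacey \cite{HL}:

\begin{theorem}
Suppose $X=[Y,H]_\theta$ is a complex interpolation space between a UMD space
$Y$ and a Hilbert space $H$, with $0<\theta<1$. Then for $1<p<\infty$ the
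Fourier series of every $f\in L^p(\mathbb T;X)$ converges almost everywhere.
\end{theorem}

Amenta and Uraltsev \cite{AU} proved variational estimates for the same class.
We remove the interpolation hypothesis in the first two of our three results.

\begin{theorem}\label{main}
Let $X$ be UMD, $\nu\ge1$ and $1<p<\infty$. Then
$\|\mathcal C_\nu f\|_{L^p(\R)}\lesssim_{X,\nu,p}\|f\|_{L^p(\R;X)}$. In
particular $f\mapsto\sup_t\|S_tf\|$ maps $L^p(\R;X)$ into $L^p(\R)$, and the
Fourier series of every $f\in L^p(\mathbb T;X)$ converges to $f$ almost
everywhere.
\end{theorem}

Thus the Carleson--Hunt inequality holds in $X$ if and only if $X$ is UMD. For
$X=\mathbb C$ and $\nu\ge2$, Theorem \ref{main} is Lie's theorem \cite{L}; see
also \cite{ZK}.

\begin{theorem}\label{var}
Let $X$ be UMD and $1<p<\infty$. There is $\rho=\rho(X,p)<\infty$ such that
$\|\mathcal V^\rho f\|_{L^p(\R)}\lesssim_{X,p}\|f\|_{L^p(\R;X)}$.
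\end{theorem}

\begin{theorem}\label{mixed}
Let $X_1,\dots,X_n$ be UMD and $\vec\epsilon\in(\R\setminus\{0\})^n$. Define
$C_n^{\vec\epsilon}$ with the product replaced by a bounded multilinear map
from $X_1\times\dots\times X_n$ into any Banach space. Let
$\mathcal L\subset\{1,\dots,n\}$ contain no two consecutive integers, and fix
$1<p_j<\infty$ for $j\in\mathcal L$. Then there is $p_0<\infty$ such that
\[
\big\|C_n^{\vec\epsilon}(f_1,\dots,f_n)\big\|_{L^r(\R)}\lesssim
\prod_{j\in\mathcal L}\|f_j\|_{L^{p_j}(\R;X_j)}
\prod_{j\notin\mathcal L}\|\hat f_j\|_{L^{p_j'}(\R;X_j)},
\qquad\frac1r=\sum_{j=1}^n\frac1{p_j},
\]
provided $p_0\le p_j<\infty$ for all $j\notin\mathcal L$.
\end{theorem}

We do not determine the best $\rho$ or $p_0$. For $X=\mathbb C$ the sharp range
of $\rho$ is in \cite{OSTTW}.

The obstacle in a general UMD space is the energy estimate, which counts the
time-frequency positions where $f$ is large. It is normally proved by
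orthogonality, and in \cite{HL} it is interpolated from a Hilbert space. We
prove it from uniform convexity alone. Each selected phase $Q$ gives a
martingale, formed by the dyadic averages of $fe^{-2\pi iQ}$. When two phases
merge, their martingales cannot both stay constant, so convexity makes the
energy grow. We weight each martingale by a small negative power of the number
of nearby phases, and the growth then pays for the decay of the weights.

Several other ideas are borrowed. That uniform convexity gives $\ell^q$
estimates for a fixed decomposition goes back to James \cite{J}, and was
applied to frequency intervals in \cite{DLV}. The summation over levels of
local Fourier coefficients follows Carleson and Hunt. The dyadic model is
Petermichl's \cite{Pe}, and the use of scale-dependent distances between
polynomials comes from \cite{L,ZK}. No form of Carleson's theorem is assumed.

\subsection{Organization}
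In \S2 we show that $\rho$ must depend on $X$ and $p$, and in \S3 we fix
definitions. The energy estimate occupies \S4 and the tree estimate \S5. They
are combined in \S6 to bound a dyadic model. Theorems \ref{main}, \ref{var} and
\ref{mixed} are proved in \S7, \S8 and \S9.

\section{A Negative Result for Variation Exponents}

The following familiar examples explain the form of Theorem \ref{var}.

\begin{prop}
Let $1<s,p<\infty$. If $\mathcal V^\rho$ maps $L^p(\R;\ell^s)$ into $L^p(\R)$,
then $\rho\ge\max\{s,p'\}$.
\end{prop}

\begin{proof}
Take $\psi\ne0$ with $\hat\psi\in C_c^\infty(-\frac12,\frac12)$, and unit
vectors $v_k\in\ell^s$. Put $f(x)=\psi(x)\sum_{k=1}^Ne^{2\pi ikx}v_k$. Cutting
at the half-integers gives $\mathcal V^\rho f\ge N^{1/\rho}|\psi|$. If the $v_k$
are distinct coordinate vectors, then $\|f\|_p\simeq N^{1/s}$. If they are all
equal, then $\|f\|_p\simeq N^{1/p'}$. Let $N\to\infty$.
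\end{proof}

\section{Essential Definitions}

Until the end of \S8, fix a UMD space $X$ and a degree $\nu$. Implicit
constants may depend on $X$, $\nu$ and the Lebesgue exponents. UMD spaces are
super-reflexive. By Pisier's renorming theorem \cite{Pi}, we may therefore
change to an equivalent norm and assume that, for some $2\le q<\infty$ and
$c_0>0$,
\begin{equation}\label{uc}
\|u\|^q+c_0\|v\|^q\le\tfrac12\big(\|u+v\|^q+\|u-v\|^q\big)\qquad(u,v\in X).
\end{equation}
(Averaging the $q$th power of the norm over rotations makes it a complex norm.)
By the same theorem $X$ has martingale cotype $q$: every martingale $(F_i)$
obeys
\begin{equation}\label{cotype}
\sum_i\mathbb E\|F_{i+1}-F_i\|^q\lesssim\sup_i\mathbb E\|F_i\|^q.
\end{equation}

\begin{definition}
A phase is a real polynomial $Q$ of degree at most $\nu$ with $Q(0)=0$. For an
interval $I$ let $[Q]_I=|I|\sup_I|\frac{d}{dx}Q|$.
\end{definition}

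This is a norm on a space of dimension $\nu$, and it bounds the oscillation of
$Q$ on $I$. Put $\eta=1/\nu$. If $I$ is one half of $\hat I$, then
\begin{equation}\label{phase}
c_\nu[Q]_{\hat I}\le[Q]_I\le\tfrac12[Q]_{\hat I},\qquad
\Big|\frac1{|I|}\int_Ie^{2\pi iQ}\Big|\lesssim[Q]_I^{-\eta}.
\end{equation}
The lower bound follows from rescaling and equivalence of norms. The last bound
is van der Corput's lemma for polynomials \cite{SW}.

\begin{definition}
A grid is a family $\D=\{y+r2^{-k}[j,j+1):j,k\in\mathbb Z\}$ with $1\le r<2$
and $y\in\R$. We write $I_k(x)$ for the member of length $r2^{-k}$ containing
$x$, and $\hat I$ for the parent of $I$. Let
\[
h=1_{[0,1/2)}-1_{[1/2,1)},\qquad\tilde h=1_{[1/4,3/4)}-1_{[0,1/4)}-1_{[3/4,1)},
\]
and let $h_I,\tilde h_I$ be their affine copies on $I$, with values $\pm1$ there.
\end{definition}

In \S4--\S6 we fix a grid, on which no constant depends, and a function
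\begin{equation}\label{standing}
f\in L^1(\R;X),\qquad\|f\|_\infty\le1.
\end{equation}

\begin{definition}
For an interval $I$, a phase $Q$ and integers $k_1<k_2$, set
\[
M_I^Q=\frac1{|I|}\int_Ife^{-2\pi iQ},\qquad
\Delta_I^Q=\frac1{|I|}\int_Ife^{-2\pi iQ}h_I,\qquad
T^Q_{k_1,k_2}(x)=\sum_{k_1\le k<k_2}\Delta^Q_{I_k(x)}\tilde h_{I_k(x)}(x).
\]
\end{definition}

The averages on the two halves of $I$ are $M_I^Q\pm\Delta_I^Q$.

\begin{definition}
A pair $(I,Q)$ with $I\in\D$ is $\lambda$-heavy if $\|M_I^Q\|>\lambda$. A family
of pairs is $D$-separated if $[Q-Q']_I\ge D$ for all distinct members
$(I,Q),(I',Q')$ with $I\subset I'$.
\end{definition}

\section{Energy Estimate}

This section contains the main new step.

\begin{prop}\label{energy}
There is an integer $\kappa=\kappa(X,\nu)\ge1$ such that, for
$0<\lambda\le\frac12$, every $\lambda^{-\kappa}$-separated family $\B$ of
$\lambda$-heavy pairs satisfies
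\[
\sum_{(I,Q)\in\B}|I|\le2\lambda^{-\kappa-1}\|f\|_1.
\]
\end{prop}

\subsection{Two Phases}

We measure the fluctuation of a martingale below $I$ by
\[
F_I(Q)=\sum_{J\in\D,\ J\subset I}\Big(\frac{|J|}{|I|}\Big)^{1+\eta}\|\Delta_J^Q\|.
\]

\begin{lemma}\label{two}
There is $d_0\ge1$ such that, whenever $d=[Q-Q']_I\ge d_0$,
\[
\|M_I^Q\|\lesssim F_I(Q)+d\,F_I(Q').
\]
\end{lemma}

\begin{proof}
Let $e=e^{2\pi i(Q'-Q)}$ and $z=|I|^{-1}\int_Ie$. On $I$ we have the Haar
expansion $fe^{-2\pi iQ'}=M_I^{Q'}+\sum_{J\subset I}\Delta_J^{Q'}h_J$, which
converges in $L^1$. Also
\[
\Big|\frac1{|J|}\int_Jh_Je\Big|\le\min\Big\{1,2\pi d\frac{|J|}{|I|}\Big\}
\lesssim\Big(d\frac{|J|}{|I|}\Big)^\eta.
\]
Multiply the expansion by $e$ and average over $I$. This gives
$\|M_I^Q-zM_I^{Q'}\|\lesssim d^\eta F_I(Q')$. By symmetry,
$\|M_I^{Q'}-\bar zM_I^Q\|\lesssim d^\eta F_I(Q)$. Hence
\[
(1-|z|^2)\|M_I^Q\|\lesssim d^\eta F_I(Q')+|z|d^\eta F_I(Q).
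\]
By \eqref{phase}, $|z|d^\eta\lesssim1$, and $|z|\le\frac12$ once $d_0$ is large.
\end{proof}

\subsection{A Weighted Energy}

Put $d_1=d_0/c_\nu$, $A=\nu+q+2$ and $\chi(d)=\min\{1,(d/d_1)^{-A}\}$.

\begin{lemma}\label{bell}
There is $\varepsilon=\varepsilon(X,\nu)\in(0,1)$ with the following property.
Let $L\ge1$ be an integer and $I_0\in\D$. Let $\B$ be a finite
$d_1L$-separated family of $\lambda$-heavy pairs $(I,Q)$ with $I\subset I_0$,
and suppose $\sum_\B1_I\le L$. Then
\[
\lambda^q\sum_\B|I|\le2L^{1-\varepsilon}|I_0|.
\]
\end{lemma}

\begin{proof}
All intervals below are members of $\D$ inside $I_0$. Let $\Xi(I)$ be the set of
phases $Q$ with $(I',Q)\in\B$ for some $I'\supset I$. Then $\#\Xi(I)\le L$. We
call $Q$ \emph{new} at $I$ if $(I,Q)\in\B$. For $Q\in\Xi(I)$ define
\[
n_I(Q)=\sum_{Q'\in\Xi(I)}\chi\big([Q-Q']_I\big)\ge1,\qquad
w_I(Q)=n_I(Q)^{-\varepsilon}.
\]
Here $\varepsilon\le1/A$ will be chosen at the end, and no implicit constant
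depends on it.

\emph{Step 1: the weights.} A phase that is new at $I$ lies at distance at least
$d_1L$ from every other member of $\Xi(I)$, and $L\chi(d_1L)\le1$. Together with
\eqref{phase} this gives, for $C_1=c_\nu^{-A}+1$,
\begin{align}
w_I(Q)&\ge\tfrac12&&\text{if $Q$ is new at $I$},\label{w1}\\
n_{\hat I}(Q)\le n_I(Q)&\le C_1n_{\hat I}(Q)&&\text{if }Q\in\Xi(\hat I).\label{w2}
\end{align}
Let $Q\in\Xi(\hat I)$. A phase $Q'$ contributes to $n_I(Q)-n_{\hat I}(Q)$ only if
it is new at $I$ or $[Q-Q']_{\hat I}>d_1$. In both cases $[Q-Q']_I\ge d_0$. So the
mean value theorem and \eqref{w2} yield
\begin{equation}\label{w3}
0\le w_{\hat I}(Q)-w_I(Q)\lesssim\varepsilon\,n_I(Q)^{-1-\varepsilon}
\sum_{\substack{Q'\in\Xi(I)\\ [Q-Q']_I\ge d_0}}\chi\big([Q-Q']_I\big).
\end{equation}
We also claim that for each $Q'\in\Xi(I)$, writing $d=[Q-Q']_I$,
\begin{equation}\label{w4}
\sum_{Q\in\Xi(I),\ d\ge d_0}n_I(Q)^{-1-\varepsilon}\chi(d)\,d^q\lesssim w_I(Q').
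\end{equation}
Since $\chi(t)\simeq(1+t)^{-A}$, the triangle inequality gives
$n_I(Q')\lesssim d^An_I(Q)$. Therefore
$n_I(Q)^{-\varepsilon}\lesssim d\,w_I(Q')$, and the left side of \eqref{w4} is
at most a constant times $w_I(Q')\sum_Qn_I(Q)^{-1}d^{-\nu-1}$. The sum of
$n_I(Q)^{-1}$ over any set of diameter at most $1$ is at most $1$. The ball
$\{d\le2^i\}$ is covered by $O(2^{i\nu})$ such sets. Summing over dyadic shells
proves \eqref{w4}.

\emph{Step 2: the balance.} Define
\begin{gather*}
\Phi_k=\sum_{|I|=2^{-k}|I_0|}|I|\sum_{Q\in\Xi(I)}w_I(Q)\|M_I^Q\|^q,\qquad
\mathcal G=\sum_I|I|\sum_{Q\in\Xi(I)}w_I(Q)\|\Delta_I^Q\|^q,\\
\mathcal R=\sum_{I\ne I_0}|I|\sum_{Q\in\Xi(\hat I)}
\big(w_{\hat I}(Q)-w_I(Q)\big)\|M_I^Q\|^q.
\end{gather*}
The quantity $\mathcal G$ is finite by \eqref{cotype}, because $\B$ is finite.
Three things happen between $\Phi_k$ and $\Phi_{k+1}$. With the old weights
kept, passing to the two halves of $I$ adds at least
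$c_0|I|w_I(Q)\|\Delta_I^Q\|^q$ for each $Q\in\Xi(I)$, by \eqref{uc}. Updating
the weights removes the corresponding terms of $\mathcal R$. Finally, each new
pair adds at least $\frac12\lambda^q|I|$, by \eqref{w1}, and such pairs also
make up $\Phi_0$.

For large $k$ all phases of $\B$ are within distance $1$ of each other on
intervals of length $2^{-k}|I_0|$. Then $n_I(Q)=\#\Xi(I)\le L$, so
$\Phi_k\le L^{1-\varepsilon}|I_0|$. Letting $k\to\infty$ we obtain
\begin{equation}\label{balance}
\tfrac12\lambda^q\sum_\B|I|+c_0\mathcal G\le L^{1-\varepsilon}|I_0|+\mathcal R.
\end{equation}

\emph{Step 3: absorbing $\mathcal R$.} Insert \eqref{w3} into $\mathcal R$. For
each pair $Q,Q'$ that appears, Lemma \ref{two} gives
$\|M_I^Q\|^q\lesssim F_I(Q)^q+d^qF_I(Q')^q$. In the first term we sum over $Q'$
using the definition of $n_I(Q)$. In the second we sum over $Q$ using
\eqref{w4}. With H\"older's inequality this gives
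\[
\mathcal R\lesssim\varepsilon\sum_I|I|\sum_{Q\in\Xi(I)}w_I(Q)F_I(Q)^q
\lesssim\varepsilon\sum_I\sum_{Q\in\Xi(I)}\sum_{J\subset I}
\Big(\frac{|J|}{|I|}\Big)^\eta|J|\,w_I(Q)\|\Delta_J^Q\|^q.
\]
If $|J|=2^{-j}|I|$, then $Q\in\Xi(J)$ and $w_I(Q)\le C_1^{\varepsilon j}w_J(Q)$ by
\eqref{w2}. Each $J$ has one ancestor for each $j$. So if
$C_1^\varepsilon\le2^{\eta/2}$, then
$\mathcal R\lesssim\varepsilon\mathcal G\sum_{j\ge0}2^{-\eta j/2}$. For small
enough $\varepsilon$ this means $\mathcal R\le c_0\mathcal G$, and
\eqref{balance} proves the lemma.
\end{proof}

\subsection{Counting Heavy Pairs}

\begin{proof}[Proof of Proposition \ref{energy}]
Let $L=\lceil(4\lambda^{-q})^{1/\varepsilon}\rceil$. Choose $\kappa$ so that
$d_1L\le\lambda^{-\kappa}$ for all $\lambda\le\frac12$. We may assume that $\B$
is finite, so that
\[
K=\sup_{I_0\in\D}\frac1{|I_0|}\sum_{(I,Q)\in\B,\ I\subset I_0}|I|<\infty.
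\]
Fix $I_0$, and let $N=\sum_{(I,Q)\in\B,\,I\subset I_0}1_I$. Go through these
pairs in order of decreasing length. Keep a pair if its interval lies in fewer
than $L$ of the intervals already kept. The kept pairs have counting function
$\min\{N,L\}$, so Lemma \ref{bell} gives
\[
\int\min\{N,L\}\le2\lambda^{-q}L^{1-\varepsilon}|I_0|\le\tfrac12L|I_0|.
\]
Thus $|\{N\ge L\}|\le\frac12|I_0|$. This set is the disjoint union of the
maximal $J\in\D$ that lie in the intervals of at least $L$ of these pairs. The
pairs inside such a $J$ contribute at most $K|J|$, and the other pairs have
counting function less than $L$. Hence $K\le\frac12K+L$, that is, $K\le2L$.

Finally, $\|f\|$ has average greater than $\lambda$ on each maximal interval of
$\B$. These intervals therefore have total length at most
$\lambda^{-1}\|f\|_1$.
\end{proof}

\begin{corollary}\label{net}
For $0<\lambda\le\frac12$ there is a countable family $\B_\lambda$ of
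$\lambda$-heavy pairs with $\sum_{\B_\lambda}|I|\le2\lambda^{-\kappa-1}\|f\|_1$
and the following property. For every $\lambda$-heavy pair $(I,Q)$ there is
$(I',Q')\in\B_\lambda$ with $I\subset I'$ and $[Q-Q']_I<\lambda^{-\kappa}$.
\end{corollary}

\begin{proof}
Heavy intervals have length at most $\lambda^{-1}\|f\|_1$. Start from the
largest scale. At each interval, add heavy pairs for as long as the family
stays $\lambda^{-\kappa}$-separated. By Proposition \ref{energy} only finitely
many are added at each interval, and the total obeys the stated bound.
\end{proof}

\section{Tree Estimate}

We use the boundedness of the dyadic shift, which we recall with its proof
(compare \cite{PP}). For finitely many $v_I\in X$ and $1<s<\infty$,
\begin{equation}\label{shift}
\Big\|\sum_Iv_I\tilde h_I\Big\|_s\le\beta_s^2\Big\|\sum_Iv_Ih_I\Big\|_s.
\end{equation}
Indeed, grouped by generations, both sums are sums of martingale differences.
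Attach an independent random sign to each generation. Since
$|h_I|=|\tilde h_I|$, the two randomized sums have the same distribution at
every point. Two applications of the UMD property give \eqref{shift}.

\begin{lemma}\label{tree}
Fix a pair $(I_0,Q)$ and $0<\mu\le5$. Let $Z(x)$ be the supremum of
$\|T^Q_{k_1,k_2}(x)\|$ over all $k_1<k_2$ such that $I_{k_1}(x)\subset I_0$ and
$\|M^Q_{I_k(x)}\|\le\mu$ for $k_1\le k\le k_2$. Put $Z(x)=0$ if there are none.
Then
\[
\|Z\|_s^s\lesssim_s\mu^{s-q}|I_0|\qquad(1<s<\infty).
\]
\end{lemma}

\begin{proof}
We drop $Q$ from the notation. Declare $I_0$ a stopping interval. If $J$ is a
stopping interval, then so are the maximal $J'\subset J$ with
$\|M_{J'}-M_J\|>2\mu$. Apply \eqref{cotype} to the martingale sampled at these
stopping times. It gives $\sum_J|J|\lesssim\mu^{-q}|I_0|$.

Let $\mathcal P(J)$ consist of the $I$ whose smallest stopping ancestor, possibly
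$I$ itself, is $J$, and which satisfy $\|\Delta_I\|\le4\mu$. The last condition
is automatic if a child of $I$ is not a stopping interval. So $\mathcal P(J)$
contains all intervals between any of its members and $J$. Consequently, the
partial sums of $\sum_{I\in\mathcal P(J)}\Delta_Ih_I$ by generations telescope
and have norm at most $6\mu$. Let $Z_J$ be the maximal function of the partial
sums of $\sum_{I\in\mathcal P(J)}\Delta_I\tilde h_I$. By \eqref{shift} and
Doob's inequality, $\|Z_J\|_s^s\lesssim\mu^s|J|$.

Now let $k_1<k_2$ be admissible at $x$. Any two of the averages $M_{I_k(x)}$,
$k_1\le k\le k_2$, differ by at most $2\mu$. So at most one of these intervals
is a stopping interval, and $\|\Delta_{I_k(x)}\|\le2\mu$ for $k_1\le k<k_2$.
The sum $T_{k_1,k_2}(x)$ thus splits into at most two runs, each inside one
$\mathcal P(J)$. Hence $Z\le4\sup_JZ_J$, and summing $\|Z_J\|_s^s$ over $J$
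proves the lemma.
\end{proof}

\section{Main Model}

For $0<\lambda\le2$ define
\[
Y_\lambda(x)=\sup\Big\{\|T^Q_{k_1,k_2}(x)\|:\ Q\text{ a phase},\ k_1<k_2,\
\|M^Q_{I_k(x)}\|<\lambda\text{ for all }k\le k_2\Big\},
\]
with $\sup\emptyset=0$. Only finitely many of the conditions are restrictive, so
it suffices to use phases with rational coefficients. In particular $Y_\lambda$
is jointly measurable in $x$ and the grid. For $\lambda=2$ the conditions are
void, and $Y_2$ is the full maximal model operator.

\begin{prop}\label{model}
For $1<p<\infty$ we have $\|Y_\lambda\|_p\lesssim\lambda^{1/(2p')}\|f\|_1^{1/p}$.
\end{prop}

\begin{proof}
Fix $x$ and $Q$, and write $M_k^Q$ for $M^Q_{I_k(x)}$. Say that $k$ has
\emph{level} $m\ge1$ if
\[
2^{-m}<\sup_{j\le k+1}\|M_j^Q\|\le2^{1-m}.
\]
If $k$ has no level, its term in $T^Q$ vanishes. The indices of a given level
are consecutive. The sums that define $Y_\lambda$ involve only levels with
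$2^{-m}<\lambda$. Level $m$ can occur only if $x$ lies in the set $\Omega_m$
where the dyadic maximal function of $\|f\|$ exceeds $2^{-m}$, and
$|\Omega_m|\le2^m\|f\|_1$.

Suppose level $m$ occurs. Let $\tau$ be the least index with
$\|M_\tau^Q\|>2^{-m}$. Every $k$ of level $m$ satisfies $k\ge\tau-1$ and
$\|\Delta^Q_{I_k(x)}\|\le2^{2-m}$. Put $k^*=\tau+(\kappa+1)m$. The terms of
level $m$ with $k<k^*$ contribute $O(m2^{-m})$.

To treat the other terms, use Corollary \ref{net} to find
$(I',Q')\in\B_{2^{-m}}$ with $I_\tau(x)\subset I'$ and
$[Q-Q']_{I_\tau(x)}<2^{\kappa m}$. By \eqref{phase},
$[Q-Q']_{I_k(x)}\le2^{-m}2^{k^*-k}$ for $k\ge k^*$. With
$\omega=e^{-2\pi i(Q-Q')(x)}$, it follows from \eqref{standing} that
\[
\|M_k^Q-\omega M_k^{Q'}\|,\quad
\|\Delta^Q_{I_k(x)}-\omega\Delta^{Q'}_{I_k(x)}\|\ \le\ 2\pi2^{-m}2^{k^*-k}
\qquad(k\ge k^*).
\]
So we may replace $Q$ by $Q'$ in these terms, with total error $O(2^{-m})$.
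Moreover $\|M_k^{Q'}\|\le9\cdot2^{-m}$ throughout their range, including its
right endpoint. The resulting sum is therefore at most $Z_{I',Q'}(x)$, the
function of Lemma \ref{tree} with $\mu=9\cdot2^{-m}$. We have shown that
\[
Y_\lambda\lesssim\sum_{m\ge1,\ 2^{-m}<\lambda}\big(m2^{-m}+Z^{(m)}\big)1_{\Omega_m},
\qquad Z^{(m)}=\sup_{(I',Q')\in\B_{2^{-m}}}Z_{I',Q'}.
\]
By Lemma \ref{tree} and Corollary \ref{net},
$\|Z^{(m)}\|_s^s\lesssim2^{-m(s-q-\kappa-1)}\|f\|_1$. Take
$s\ge\max\{p,2p'(q+\kappa+1)\}$. H\"older's inequality on $\Omega_m$ gives
\[
\|Z^{(m)}1_{\Omega_m}\|_p\lesssim2^{-m(1/p'-(q+\kappa+1)/s)}\|f\|_1^{1/p}
\le2^{-m/(2p')}\|f\|_1^{1/p}.
\]
Also $\|m2^{-m}1_{\Omega_m}\|_p\le m2^{-m/p'}\|f\|_1^{1/p}$. Now sum in $m$.
\end{proof}

\section{Estimates for the Polynomial Carleson Operator}

\subsection{Discretization}

Let $\varphi(t)=\int\tilde h(u)h(u-t)\,du$. This function is odd, Lipschitz and
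supported in $[-1,1]$, and
$\int_0^1\varphi=\int_0^1\tilde h(u)\min\{u,1-u\}\,du=\frac18$. For a phase $Q$
write $g=fe^{-2\pi iQ}$, and for $0<a<b<\infty$ define
\begin{equation}\label{H}
H^Q_{a,b}(x)=\int_a^b\int_\R\varphi(t)g(x-\ell t)\,dt\,\frac{d\ell}\ell
=\int_\R g(x-t)\Big[\int_{|t|/b}^{|t|/a}\varphi\Big]\frac{dt}t.
\end{equation}
For Schwartz $f$ we may let $a\to0$ or $b\to\infty$, and
$H^Q_{0,\infty}(x)=\frac18\,\pv\int g(x-t)\,dt/t$.

Suppose $I\ni x$ has length $\ell$ and uniformly distributed position. Then the
mean of $\Delta_I^Q\tilde h_I(x)$ is $\int\varphi(t)g(x-\ell t)\,dt$. Let
$\D_{r,y}$ be the grid with parameters $r,y$. For every integer $n$ with
$2^n\ge b$ we obtain
\[
H^Q_{a,b}(x)=\int_1^2\frac1{r2^n}\int_0^{r2^n}
\sum_{\substack{I\in\D_{r,y},\ x\in I\\a<|I|\le b}}\Delta_I^Q\tilde h_I(x)\,dy\,\frac{dr}r.
\]
For $f$ as in \eqref{standing}, let $\bar Y_\lambda(x)$ be the lower limit as
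$n\to\infty$ of the same averages of $Y_\lambda(x)$. Proposition \ref{model},
Minkowski's inequality and Fatou's lemma give
\begin{equation}\label{Ybar}
\|\bar Y_\lambda\|_p\lesssim\lambda^{1/(2p')}\|f\|_1^{1/p}\qquad(1<p<\infty).
\end{equation}
By the definition of $Y_\lambda$,
\begin{equation}\label{early}
\|H^Q_{a,b}(x)\|\le\bar Y_\lambda(x)\quad\text{if }\|M_I^Q\|<\lambda
\text{ for every interval $I\ni x$ with }|I|\ge a/2.
\end{equation}

\subsection{Restricted Type Estimates}

\begin{proof}[Proof of Theorem \ref{main}]
The operator $\mathcal Hf=\sup_{Q,a,b}\|H^Q_{a,b}\|$ is sublinear. Take
$\lambda=2$ in \eqref{Ybar} and \eqref{early}. This gives
$\|\mathcal Hf\|_p\lesssim|E|^{1/p}$ whenever $\|f(\cdot)\|\le1_E$, for every
$1<p<\infty$. By Marcinkiewicz interpolation, $\mathcal H$ maps $L^p(\R;X)$ into
$L^p(\R)$. Polynomials in $y$ of degree at most $\nu$ are also polynomials in
$x-y$, so $\mathcal C_\nu f\le8\mathcal Hf$. The bound for $\sup_t\|S_tf\|$
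follows from
\begin{equation}\label{partial}
\pv\int f(x-y)e^{2\pi ity}\,\frac{dy}y=\pi i\big(2S_tf(x)-f(x)\big).
\end{equation}

Now let $f$ be an $X$-valued trigonometric polynomial. Take
$\zeta\in C_c^\infty(\R)$ equal to $1$ on $[-1,2]$. On $[-\frac12,\frac12]$ the
Dirichlet kernel differs from $\sin((2N+1)\pi y)/(\pi y)$ by $O(1)$. Hence on
$[0,1]$ the $N$th partial sum of $f$ differs from
$(S_{N+1/2}-S_{-N-1/2})(\zeta f)$ by $O(\|f\|_{L^1(\mathbb T;X)})$. This proves
the maximal inequality on $\mathbb T$. Almost everywhere convergence follows
from the density of trigonometric polynomials.
\end{proof}

\section{Variational Estimates}

We use one more known result, which concerns a single frequency. Let $X$ be UMD
with martingale cotype $q$, and fix $\rho_0>q$. Then the operator
\[
vg(x)=V^{\rho_0}\Big(\ell\mapsto\frac1{2\ell}\int_{|y|\le\ell}g(x-y)\,dy\Big)
+V^{\rho_0}\Big(\ell\mapsto\int_{|y|>\ell}g(x-y)\,\frac{dy}y\Big)
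\]
maps $L^2(\R;X)$ into $L^2(\R)$. The bound for the first term is due to Hong
and Ma \cite{HM}, and that for the second to Hong, Liu and Ma \cite{HLM}.

Take $\nu=1$ and identify the phase $\xi y$ with $\xi$, so that
$[\xi]_I=|\xi||I|$. Let $f\in C_c^\infty(\R;X)$ with $\|f\|_\infty\le1$. By
\eqref{H},
\[
U(x;\xi,\ell):=e^{2\pi i\xi x}H^\xi_{0,\ell}(x)
=\pv\int f(x-\ell t)e^{2\pi i\xi\ell t}\,\sigma(t)\,\frac{dt}t,
\qquad\sigma(t)=\int_{|t|}^\infty\varphi.
\]
The function $\sigma$ is even, Lipschitz and supported in $[-1,1]$. Put
$U(x;\xi)=e^{2\pi i\xi x}H^\xi_{0,\infty}(x)$. By \eqref{partial},
$\mathcal V^\rho f(x)$ is a constant multiple of the $\rho$-variation of
$U(x;\cdot)$.

\begin{lemma}\label{approx}
For $0<\lambda\le\frac12$ there are functions $U_\lambda(x;\xi)$ and
$W_\lambda(x)$ such that, for almost every $x$,
\[
\sup_\xi\|U(x;\xi)-U_\lambda(x;\xi)\|\le\bar Y_\lambda(x),\qquad
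V^{\rho_0}\big(U_\lambda(x;\cdot)\big)\le W_\lambda(x).
\]
Moreover $\int W_\lambda^{1/3}\lesssim\lambda^{-C}\|f\|_1$, where $C$ depends only
on $X$.
\end{lemma}

\begin{proof}
Use the standard dyadic grid. Let $\B=\B_{\lambda/4}$, $D=(4/\lambda)^\kappa$ and
$R=20D/\lambda$. Write $RI'$ for the concentric dilate of $I'$. The function
$N=\sum_{(I',\theta)\in\B}1_{RI'}$ is integrable. Where it is finite, define
\[
b(x,\xi)=\max_{(I',\theta)\in\B,\ x\in RI'}R\min\Big\{|I'|,\frac1{|\xi-\theta|}\Big\},
\qquad U_\lambda(x;\xi)=U\big(x;\xi,b(x,\xi)\big).
\]
Both are taken to be zero if $N(x)=0$.

Suppose $I\ni x$ is any interval with $\|M_I^\xi\|\ge\lambda$. Cut it along the
dyadic intervals with length in $(\lambda|I|/8,\lambda|I|/4]$. The two end pieces
contribute at most $\lambda/2$ to $M_I^\xi$. So some dyadic $J\subset I$ of this
length has $\|M_J^\xi\|\ge\lambda/2$. Corollary \ref{net} gives
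$(I',\theta)\in\B$ with $J\subset I'$ and $|\xi-\theta||J|<D$. Since
$|I|<8|J|/\lambda$, we get $x\in RI'$ and $|I|<b(x,\xi)/2$. The first estimate of
the lemma now follows from \eqref{early}.

The continuous function $b(x,\cdot)$ is built from $2N(x)$ functions, any two of
which either coincide or cross at most twice. So the $\xi$-axis splits into
$O(N(x)^2)$ intervals. On each of them one of the following holds for a fixed
$(I',\theta)\in\B$ with $x\in RI'$.

(i) We have $b=R|I'|$ and $|\xi-\theta|\le1/|I'|$. Since
$\|\partial_\xi U(x;\xi,\ell)\|\lesssim\ell$, the total variation of $U_\lambda$
on this interval is $O(R)$.

(ii) We have $\xi=\theta\pm R/\ell$ with a fixed sign, where $\ell=b\le R|I'|$. Put
$g_{I',\theta}(y)=f(y)e^{-2\pi i\theta y}1_{3RI'}(y)$. Then
\[
U_\lambda(x;\xi)=e^{2\pi i\theta x}\,\pv\int g_{I',\theta}(x-\ell t)
\Big[\frac{\sigma(t)\cos2\pi Rt}t\pm i\,\frac{\sigma(t)\sin2\pi Rt}t\Big]dt.
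\]
The functions $\sigma(t)\cos2\pi Rt$ and $\sigma(t)t^{-1}\sin2\pi Rt$ are even,
supported in $[-1,1]$, and have Lipschitz constants $O(R^2)$. Each is therefore
a superposition of the functions $1_{[-a,a]}$, $0<a\le1$, with total mass
$O(R^2)$. So the $\rho_0$-variation of $U_\lambda$ on this interval is
$O(R^2vg_{I',\theta}(x))$.

We may thus take for $W_\lambda$ a constant multiple of $R^2N^2G$, where
$G=\sum_\B(1+vg_{I',\theta})1_{RI'}$. By Cauchy--Schwarz and the $L^2$ bound for
$v$, we have $\int G\lesssim R\sum_\B|I'|$. The same bound holds for $\int N$.
H\"older's inequality gives
$\int W_\lambda^{1/3}\lesssim R^{5/3}\sum_\B|I'|$, and Corollary \ref{net}
finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{var}]
For $m\ge1$ write $u_m,y_m,z_m$ for $U_\lambda,\bar Y_\lambda,W_\lambda$ with
$\lambda=2^{-m}$. Put $u_0=0$, $y_0=\bar Y_2$ and $z_0=0$. By \eqref{Ybar},
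$y_m\to0$ almost everywhere, so $U=\sum_{m\ge0}(u_{m+1}-u_m)$. Let
$\vartheta=\rho_0/\rho$. Every path $u$ obeys
$V^\rho(u)\le(2\sup\|u\|)^{1-\vartheta}V^{\rho_0}(u)^\vartheta$. Hence
\[
\mathcal V^\rho f\lesssim\sum_{m\ge0}(y_m+y_{m+1})^{1-\vartheta}(z_m+z_{m+1})^\vartheta.
\]
For small $\vartheta$, define $p_1\in(p,\infty)$ by
$1/p=(1-\vartheta)/p_1+3\vartheta$. Apply H\"older's inequality, \eqref{Ybar} with
exponent $p_1$, and Lemma \ref{approx}. The $m$th term then has $L^p$ norm
\[
\lesssim2^{-m(1-\vartheta)/(2p')}\,2^{3Cm\vartheta}\,\|f\|_1^{1/p}.
\]
This is summable when $\rho$ is large, so
$\|\mathcal V^\rho f\|_p\lesssim\|f\|_1^{1/p}$.

Choose one $\rho$ that works for two exponents on either side of $p$. Restrict
the frequencies in $\mathcal V^\rho$ to a finite set. The operator is then
continuous on these Lebesgue spaces, so the estimates extend to all $f$ with
$\|f(\cdot)\|\le1_E$. Marcinkiewicz interpolation gives the $L^p$ bound uniformly
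in the finite set, and monotone convergence removes the restriction.
\end{proof}

\section{Mixed Estimates for Degenerate Simplexes}

By a theorem of Bourgain \cite{B2}, every UMD space satisfies the
Hausdorff--Young inequality $\|f\|_p\lesssim\|\hat f\|_{p'}$ for all large $p$.
The next lemma is the Christ--Kiselev argument, in the variational form found
in \cite{OSTTW}.

\begin{lemma}\label{ck}
If $X$ satisfies this inequality and $p'<\rho\le p<\infty$, then
$\|\mathcal V^\rho f\|_p\lesssim\|\hat f\|_{p'}$.
\end{lemma}

\begin{proof}
Let $\|\hat f\|_{p'}=1$. Choose nested partitions of $\R$ into intervals $E_j^m$,
$0\le j<2^m$, with $\int_{E_j^m}\|\hat f\|^{p'}=2^{-m}$. Let $f_j^m$ be the part
of $f$ with frequencies in $E_j^m$. Up to a set on which $\hat f$ vanishes
almost everywhere, any interval is a disjoint union of sets $E_j^m$, with at
most two for each $m$. So
$\mathcal V^\rho f\le2\sum_m(\sum_j\|f_j^m\|^\rho)^{1/\rho}$. By Minkowski's
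inequality the $m$th term has $L^p$ norm $O(2^{m(1/\rho-1/p')})$, which is
summable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mixed}]
For $j\in\mathcal L$ take $\rho_j=\rho(X_j,p_j)$ from Theorem \ref{var}. Choose
$1<\rho_*<2$ with $1/\rho_*+1/\rho_j>1$ for all $j\in\mathcal L$, and put
$\rho_j=\rho_*$ for $j\notin\mathcal L$. Then $1/\rho_j+1/\rho_{j+1}>1$ for every
$j<n$. Take $p_0>2$ so large that $p_0'<\rho_*$ and each $X_j$ satisfies the
Hausdorff--Young inequality for all $p\ge p_0$.

Fix $x$ and let $u_j(t)=S_tf_j(\epsilon_jx)$. Define paths in the projective
tensor products by $P_1=u_1$ and
$P_{j+1}(t)=\int_{-\infty}^tP_j\otimes du_{j+1}$. They vanish at $-\infty$.
Young's inequality \cite{Y} therefore gives
$V^{\rho_{j+1}}(P_{j+1})\lesssim V^{\rho_j}(P_j)V^{\rho_{j+1}}(u_{j+1})$.
Consequently
\[
C_n^{\vec\epsilon}(f_1,\dots,f_n)(x)\lesssim\sup_t\|P_n(t)\|
\lesssim\prod_{j=1}^n\mathcal V^{\rho_j}f_j(\epsilon_jx).
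\]
Apply H\"older's inequality. Then use Theorem \ref{var} for $j\in\mathcal L$ and
Lemma \ref{ck} for $j\notin\mathcal L$.
\end{proof}

\end{document}
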